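\documentclass[11pt, a4paper]{amsart}
\usepackage{amsmath, amsthm, amssymb}

\newcommand{\bP}{\mathbb{P}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bN}{\mathbb{N}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\sB}{\mathsf{B}}
\newcommand{\sd}{\mathsf{d}}
\newcommand{\rd}{\mathrm{d}}
\newcommand{\hnv}{h_{\mathrm{nv}}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Span}{\operatorname{span}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{mainth}{Theorem}
\theoremstyle{definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem*{question}{Question}
\theoremstyle{remark}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{example}[theorem]{Example}
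\numberwithin{equation}{section}

\begin{document}

\title[Subvarieties of small degree and small height]{The number of
subvarieties of small degree and small height, with applications to
polarized dynamics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every polarized dynamical system of dimension $g$ over a number field,
we show that the subvarieties of degree at most $D$ whose canonical height
is zero, or polynomially small, have total degree at most $D^{g+1}$ times
a power of $\log D$. The exponent $g+1$ is optimal for subvarieties of each
dimension $0,\ldots,g-1$. The main step is to put all small points lying on
hypersurfaces of a given degree on one hypersurface of controlled degree.
As an application, we obtain exponential lower bounds for the degrees of
almost all periodic points of any endomorphism of $\bP^N$ of degree $>1$
over a number field.
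\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Fix $N\in\bN=\{1,2,\ldots\}$ and a number field $k\subset\Qb\subset\bC$,
and write $S_m$ for the space of forms of degree $m$ over $k$ in $N+1$
variables. By a $k$-{\itshape variety} we mean a reduced closed subscheme
of $\bP^N_k$ which is irreducible over $k$, and we identify it with its set
of $\Qb$-points. Its {\itshape degree} is the sum of the degrees of its
geometric components. Thus a $k$-variety of dimension $0$ is the Galois
orbit of a point $x$, and its degree is $[k(x):k]$. The {\itshape Hilbert
function} $H_A(m)$ of a subset $A\subset\bP^N(\Qb)$ is the number of
independent linear conditions which $A$ imposes on complex forms of
degree $m$.

On the projective line, Okuyama \cite{Oku}, extending
Favre--Rivera-Letelier \cite{FR}, proved that a Galois stable divisor is
close to the equilibrium measure once its height and its diagonal are
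small, and he applied this to the divisors $[f^n=a]$ of dynamics. In higher
dimensions there is a further obstruction. By Yuan's theorem \cite{Yuan},
Galois orbits of small points equidistribute unless a subsequence is trapped
in a proper subvariety, which can then be taken to have height zero. To
describe these subvarieties is the dynamical Manin--Mumford and Bogomolov
problem (\cite{Zhang,GTZ}; see \cite{GT,JY} for recent work). Our purpose is
to determine how many of them there can be. Up to logarithms, no polarized
dynamical system has more of them than a torus of the same dimension.

\subsection{Heights with logarithmic defect}
Let $\hnv$ be the absolute logarithmic Weil height on a projective space.
We say that a $\Gal(\Qb/k)$-invariant function
$h:\bP^N(\Qb)\to[0,+\infty]$ has {\itshape logarithmic defect} $c\in\bN$
over $k$ if, for every $m\in\bN$, there is a basis $s=(s_1,s_2,\ldots)$ of
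$S_m$ such that
\begin{gather}
 \hnv(s_1(x):s_2(x):\cdots)\le m\cdot h(x)+c\log(3m)
 \quad\text{on }\bP^N(\Qb).\label{eq:defect}
\end{gather}
Canonical heights of endomorphisms have this property, by a construction of
Baker \cite{Baker} and Looper \cite{Looper} (see Lemma \ref{th:basis}).
A $k$-variety $Z$ is $\eta$-{\itshape small} if its points with $h\le\eta$
are Zariski dense in $Z$.

In Theorems \ref{th:count}, \ref{th:hyper}, and \ref{th:family}, $h$ is any
function with logarithmic defect $c$ over $k$, the constants $C_1,C_2$
depend only on $N$, and
\begin{gather*}
 \Delta:=c\cdot[k:\bQ],\qquad \kappa:=6(N+1)^2+5.
\end{gather*}

\subsection{Counting small subvarieties}
Our principal result is the following.

\begin{mainth}\label{th:count}
Let $V$ be a $k$-variety of dimension $g$, let $0\le j<g$ and $D\in\bN$,
and set $\Lambda:=C_1\Delta(\log(3\Delta D))^{\kappa+1}$. Then
\begin{gather}
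 \sum_Z\deg Z\le\Lambda^{g-j}D^{g+1}\deg V,\label{eq:count}
\end{gather}
where $Z$ ranges over all $(\Lambda D^{j+2})^{-1}$-small $k$-varieties
$Z\subset V$ of dimension $j$ and degree $\le D$.
\end{mainth}

The exponent $g+1$ of $D$ and the exponent $g-j$ of $[k:\bQ]$ are both
optimal, for all $g$ and $j$ (Section \ref{sec:examples}). Theorem
\ref{th:count} is obtained by repeated use of the next result. In it, each
$Z$ is assumed to lie on a hypersurface section of $W$ of its own, and the
conclusion is that a single hypersurface section contains them all.

\begin{mainth}\label{th:hyper}
Let $W$ be a $k$-variety, let $\omega,\Theta\in\bN$, and set
\begin{gather}
 M:=C_2\Delta\,\omega\,\Theta\,(\log(3\Delta\omega))^{\kappa}.\label{eq:M}
\end{gather}
There is a form over $k$ of degree $\le M$ which does not vanish identically
on $W$, but vanishes on every $M^{-1}$-small $k$-variety $Z\subset W$
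satisfying
\begin{gather}
 H_Z(\omega)<H_W(\omega)\quad\text{and}\quad H_Z(\omega)\le\Theta.
 \label{eq:special}
\end{gather}
\end{mainth}

The number $M$ does not depend on $W$. One consequence is that polynomially
many subvarieties account for the small points on all subvarieties defined
in a given degree.

\begin{mainth}\label{th:family}
Let $\omega\in\bN$ and define $M$ by \eqref{eq:M} with
$\Theta=(\omega+1)^N$. There is a family $\cW$ of $k$-varieties, whose
members of codimension $r$ have total degree $\le M^r$ for each $r$, with
the following property. If $Y\subset\bP^N$ is the common zero set of some
forms over $k$ of degree $\le\omega$, then every point $x\in Y$ with
$h(x)\le 1/M$ lies on a member of $\cW$ which is contained in $Y$.
\end{mainth}

\subsection{Small subvarieties in polarized dynamics}
A {\itshape polarized dynamical system} $(X,f,\cL)$ over $k$ consists of a
projective variety $X$, an ample line bundle $\cL$, and an endomorphism $f$
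with $f^*\cL\cong\cL^{\otimes d}$ for some $d>1$. We measure degrees by
$\cL$ and smallness by the canonical height $\hat h_f$ of Call--Silverman
\cite{CS}. A subvariety has canonical height zero if and only if it is
$\eta$-small for every $\eta>0$ \cite{Zhang}. Examples are the preperiodic
subvarieties, and all subvarieties in which the preperiodic points are
Zariski dense.

\begin{mainth}\label{th:dynamics}
Let $(X,f,\cL)$ be a polarized dynamical system of dimension $g\ge1$ over
$k$. There is $b>0$ such that the following hold for all large $D$.
\begin{enumerate}
\item[(i)] For $0\le j<g$, the $D^{-j-2}(\log D)^{-b}$-small
$k$-subvarieties of $X$ of dimension $j$ and degree $\le D$ are at most
$D^g(\log D)^b$ in number, and their total degree is at most
$D^{g+1}(\log D)^b$. In particular,
\begin{gather*}
 \#\{x\in X(\Qb)\text{ preperiodic}:[k(x):k]\le D\}\le D^{g+1}(\log D)^b.
\end{gather*}
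\item[(ii)] The points of degree $\le D$ with
$\hat h_f\le D^{-1-1/g}(\log D)^{-b}$ lie on a hypersurface of $X$ of degree
at most $D^{1+1/g}(\log D)^b$.
\item[(iii)] If $[k':k]\le D$, then $X(k')$ contains at most
$D^g(\log D)^b$ points with $\hat h_f\le D^{-1}(\log D)^{-b}$.
\end{enumerate}
\end{mainth}

The closest earlier work is that of Yap \cite[\S1, \S10]{Yap}. For smooth
$X$, he showed that the preperiodic points of degree $\le D$ lie on a
hypersurface of degree $O(D^e)$, where $e$ depends on $f$. This bounds their
number polynomially when $g=1$. He also bounded polynomially the number of
periodic points of degree $\le D$ for those maps of $\bP^2$ which have
finitely many periodic curves. For abelian varieties, he obtained (ii) with
height $O(D^{-8})$ and degree $O(D^{33})$. For preperiodic subvarieties of
positive dimension and bounded degree, finiteness is in Hutz \cite{Hutz},
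and we know of no earlier polynomial bound for general systems. Assertion
(iii), with better logarithmic factors, is due to Baker \cite{Baker} for
$X=\bP^1$; for abelian varieties, see Masser \cite{Masser} and
Gaudron--R\'emond \cite{GR}.

Assertion (i) is a polynomial lower bound of Lehmer and Bogomolov type with
polynomially many exceptions. We do not identify the exceptions, so the
dynamical Lehmer and Bogomolov conjectures are not proved here. We have
made no effort to optimize the logarithms.

\subsection{Application to Galois orbits}
The equidistribution of the whole divisor $[f^n=a]$, as in \cite{Oku},
leaves the following open.

\begin{question}
Into how many Galois orbits, and how small ones, can the roots of $f^n=a$,
or the fixed points of $f^n$ in higher dimensions, split?
\end{question}

\begin{mainth}\label{th:orbits}
Let $f$ be an endomorphism of $\bP^N$ of algebraic degree $d>1$ over $k$,
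and let $\Sigma_n$ be the set of fixed points of $f^n$. As $n\to\infty$,
the set $\Sigma_n$ consists of $O(n^{\kappa+1}d^{nN^2/(N+1)})$ Galois
orbits, and all but $O(d^{nN}/n)$ of its points $x$ satisfy
\begin{gather*}
 [k(x):k]\ge n^{-\kappa-1}d^{nN/(N+1)}.
\end{gather*}
If $N=1$ and $a\in k(z)$, the same holds for the set $\Sigma_n$ of roots of
$f^n=a$.
\end{mainth}

The number of distinct fixed points of $f^n$ is asymptotic to $d^{nN}$
\cite{BD}, so the lower bound holds for almost all of them. For the power
map they all have degree $\le d^n$. An exponential lower bound with an
unspecified base was proved in \cite{Yap} in dimensions one and two.

\subsection{Method and organization}
The product formula prevents a Galois stable set of small points, if it is
in general position, from concentrating in a region where forms have few
essentially independent restrictions. An orbit satisfying
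\eqref{eq:special} occupies only a few among many small cells. We choose
some cells at random and keep only the orbits which visit them. The
resulting set is Galois stable and concentrated, so it lies on a
hypersurface.

Pigeonholing at one archimedean place is the method of \cite{Baker} and of
the earlier work on elliptic curves cited there, and playing small orbits
against equidistribution is the idea of \cite{Yap}. The new point is that we
define the cells, and count the functions on them, by linear algebra from
the points themselves. Consequently nothing depends on the regularity of a
Green function, or on the degree, the height, or the singularities of $W$.
This gives the optimal exponent and lets us repeat the argument on the
hypersurfaces it produces.

Section \ref{sec:hilbert} contains what we need on Hilbert functions.
Sections \ref{sec:local} and \ref{sec:global} give the local and the global
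estimates, and in Section \ref{sec:selection} we select the orbits.
Theorems \ref{th:count}--\ref{th:family} are proved in Section
\ref{sec:proofs}, and Theorems \ref{th:dynamics} and \ref{th:orbits} in
Section \ref{sec:dynamics}. Section \ref{sec:examples} treats optimality
and H\'enon maps.

\section{Background on Hilbert functions}\label{sec:hilbert}

\begin{notation}
In Sections \ref{sec:hilbert}--\ref{sec:proofs}, the constants implied by
$\ll$, $\gg$, and $O(\cdot)$ depend only on $N$. An {\itshape orbit} is a
$\Gal(\Qb/k)$-orbit.
\end{notation}

If $A$ is a Galois stable subset of a $k$-variety $W$, then the ideals of
$A$ and $W$ are defined over $k$. Hence $H_A(m)<H_W(m)$ if and only if some
form in $S_m$ vanishes on $A$ but not on $W$. The homogeneous coordinate
ring of $W$ over $k$ is a domain, so this inequality then persists in all
higher degrees.

\begin{fact}
For every $k$-variety $Z$ of dimension $j$ and every $n\ge0$,
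\begin{gather}
 \binom{n+j}{j}\le H_Z(n)\le\binom{n+j}{j}\deg Z\le(n+1)^j\deg Z.
 \label{eq:chardin}
\end{gather}
The lower bound follows from Noether normalization, and the upper bound is
Chardin's theorem \cite{Chardin}, applied to each geometric component.
\end{fact}

\begin{lemma}\label{th:upper}
For every $A\subset\bP^N(\Qb)$ and all integers $1\le n\le n'$,
\begin{gather}
 H_A(n')\le(n'/n)^NH_A(n).\label{eq:doubling}
\end{gather}
If $A$ is a Galois stable subset of a $k$-variety $W$ and
$H_A(\omega)<H_W(\omega)$, then
\begin{gather}
 H_A(n)\le(N\omega/n)H_W(n)\quad\text{for every }n\ge\omega.\label{eq:thin}
\end{gather}
\end{lemma}

\begin{proof}
The monomials outside an initial ideal of the ideal of $A$ form a set closed
under division, and $H_A(n)$ of them have degree $n$. The exponents of those
of degree $n+1$ add up to $(n+1)H_A(n+1)$. Each non-zero exponent in this
sum is obtained by raising by one an exponent of such a monomial of degree
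$n$. Hence $(n+1)H_A(n+1)\le(n+N+1)H_A(n)$, that is,
$H_A(n)/\binom{n+N}{N}$ is non-increasing. This gives \eqref{eq:doubling}.

Multiplication by a form in $S_\omega$ vanishing on $A$ but not on $W$ shows
that $H_A(n)\le H_W(n)-H_W(n-\omega)$. By \eqref{eq:doubling},
$H_W(n-\omega)\ge(1-\omega/n)^NH_W(n)$, and \eqref{eq:thin} follows.
\end{proof}

The next proof combines a valuation as in Okounkov \cite{Okounkov} with a
triangulation as in Matolcsi--Ruzsa \cite{MR}.

\begin{lemma}\label{th:lower}
For every $k$-variety $W$ of dimension $i\ge1$ and all integers
$1\le w\le w'$, we have $H_W(w'-1)\gg(w'/w)^iH_W(w-1)$.
\end{lemma}

\begin{proof}
For $w=1$ this follows from \eqref{eq:chardin}, and for $w'/w\le2i+4$ from
the monotonicity of $H_W$. In the remaining case, taking $n=w-1$ and
$a=\lfloor w'/w\rfloor-1$, it is enough to prove that
\begin{gather}
 H_W((a+1)n)\ge\frac{1}{i+1}\binom{a-1}{i}H_W(n)
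 \quad\text{for }a,n\in\bN.\label{eq:sumset}
\end{gather}
Choose linear forms $y_0,\ldots,y_i$ over $k$ defining a finite map
$W\to\bP^i$ which is \'etale over $(1:0:\cdots:0)$. The completed local ring
of $W$ at a closed point of this fiber is $k'[[z_1,\ldots,z_i]]$, where
$z_r=y_r/y_0$ and $k'/k$ is a finite field extension. The image $R_n$ of
$y_0^{-n}S_n$ in this ring has dimension $H_W(n)$ over $k$. Order the
exponents $\gamma\in\bZ_{\ge0}^i$ lexicographically. Let
$E_n(\gamma)\subset k'$ be the $k$-space of the coefficients of $z^\gamma$
in those elements of $R_n$ which contain no smaller exponent. Then
\begin{gather*}
 H_W(n)=\sum_\gamma\dim_kE_n(\gamma)\quad\text{and}\quad
 E_n(\gamma)E_{n'}(\gamma')\subset E_{n+n'}(\gamma+\gamma').
\end{gather*}
Set $\Gamma:=\{\gamma:E_n(\gamma)\neq0\}$, and let $a\Gamma$ be its $a$-fold
sumset. Some $\gamma_0$ has $\dim_kE_n(\gamma_0)\ge H_W(n)/\#\Gamma$. Since
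$k'$ is a field, the same bound holds for $E_{(a+1)n}(\gamma)$ whenever
$\gamma\in\gamma_0+a\Gamma$. Thus
$H_W((a+1)n)\ge H_W(n)\cdot\#(a\Gamma)/\#\Gamma$.

The set $\Gamma$ contains $0$ and the standard basis vectors. Triangulate
its convex hull so that the set of vertices is exactly $\Gamma$. There are
at least $\#\Gamma/(i+1)$ simplices of dimension $i$. For each of them, the
sums of $a$ of its vertices in which every vertex occurs are
$\binom{a-1}{i}$ distinct points of $a\Gamma$ in the interior of the dilated
simplex. These interiors are disjoint, which gives \eqref{eq:sumset}.
\end{proof}

For $k$-varieties $Z\subsetneq W$, let $w(Z,W)\in\bN$ be the least $n$ with
$H_Z(n)<H_W(n)$. The following converse to B\'ezout's inequality is of a
known kind (cf.\ Chardin--Philippon \cite{CP} and Walsh \cite{Walsh}).

\begin{lemma}\label{th:converse}
Let $Z=W_j\subset W_{j+1}\subset\cdots\subset W_g$ be $k$-varieties with
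$\dim W_i=i$. Then $\prod_{i=j+1}^gw(Z,W_i)\ll\deg Z$.
\end{lemma}

\begin{proof}
Set $w_i:=w(Z,W_i)$ and $w_{g+1}:=1$, so that
$w_{g+1}\le w_g\le\cdots\le w_{j+1}$. As $H_Z=H_{W_i}$ in degrees $<w_i$,
Lemma \ref{th:lower} for $W_i$ reads
$H_Z(w_i-1)\gg(w_i/w_{i+1})^iH_Z(w_{i+1}-1)$. Multiplying these
inequalities and using \eqref{eq:chardin}, we get
\begin{gather*}
 w_{j+1}^j\prod_{i=j+1}^gw_i\ll H_Z(w_{j+1}-1)\le w_{j+1}^j\deg Z.\qedhere
\end{gather*}
\end{proof}

\section{Local estimates at an archimedean place}\label{sec:local}

Let $\Sigma\subset\bP^N(\Qb)$ be finite. A {\itshape unit field of degree}
$n$ on $\Sigma$ is a map $e$ from $\Sigma$ to the unit sphere of a finite
dimensional Hermitian space such that, in some linear coordinates, $e(x)$
is proportional to $(P_1(x),P_2(x),\ldots)$ for fixed complex forms $P_i$ of
degree $n$. Degrees add under tensor products, and
\begin{gather}
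 \dim\Span e(A)\le H_A(n)\quad\text{for every }A\subset\Sigma.\label{eq:span}
\end{gather}
A unit field $e$ pulls the Fubini--Study distance back to a pseudometric
\begin{gather*}
 \sd_e(x,y):=\arccos|\langle e(x),e(y)\rangle|\quad\text{on }\Sigma.
\end{gather*}
If $\sd_e(x,y)>\theta\ge0$, then
$|\langle e(x),e(y)\rangle|\le\exp(-\theta^2/2)$.

\subsection{Spreading out a measure}
The following is a variant of the radial isotropic position of Barthe
\cite{Barthe} and Forster \cite{Forster}.

\begin{lemma}\label{th:isotropic}
Let $\nu$ be a probability measure on $\Sigma$, let $\lambda>0$, and let
$v:\Sigma\to\bC^r\setminus\{0\}$ satisfy
$\nu(A)\le\lambda\dim\Span v(A)$ for every $A\subset\Sigma$. Then there is a
Hermitian inner product on $\bC^r$ for which $e:=v/\|v\|$ satisfies
$\int|\langle e,\xi\rangle|^2\rd\nu\le2\lambda$ for every unit vector $\xi$.
In particular, every $\sd_e$-ball of radius $\pi/4$ has measure at most
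$4\lambda$.
\end{lemma}

\begin{proof}
On the set of positive definite Hermitian forms $Q$ bounded above by the
standard one, consider
\begin{gather*}
 \Phi(Q):=\int\log Q(v)\rd\nu-2\lambda\log\det Q.
\end{gather*}
Take a sequence of such forms with $\det Q\to0$, denote the eigenvalues by
$q_1\le\cdots\le q_r$, and set $q_{r+1}:=1$. Along a subsequence,
corresponding orthonormal eigenbases converge. Let $U_i$ be the span of the
first $i$ limit vectors. If $v(x)\in U_i\setminus U_{i-1}$, then
$Q(v(x))/q_i$ is bounded away from $0$. Hence, for some $C$ independent of
the term of the subsequence,
\begin{gather*}
 \int\log Q(v)\rd\nu\ge-\sum_{i=1}^r\nu(v^{-1}(U_i))\log\frac{q_{i+1}}{q_i}-C
 \ge\lambda\log\det Q-C,
\end{gather*}
because $\nu(v^{-1}(U_i))\le\lambda i$. So $\Phi\to+\infty$ along the
subsequence. It follows that $\Phi$ attains its minimum at some $Q$, which
we take as the inner product. For a unit vector $\xi$ and $0\le\epsilon<1$,
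comparing $Q$ with $Q-\epsilon|\langle\cdot,\xi\rangle|^2$ gives
\begin{gather*}
 \int\log(1-\epsilon|\langle e,\xi\rangle|^2)\rd\nu
 -2\lambda\log(1-\epsilon)\ge0.
\end{gather*}
Differentiating at $\epsilon=0$ proves the first assertion. The second
follows since $\cos^2(\pi/4)=1/2$.
\end{proof}

\subsection{Localized interpolation at Fekete points}
The next lemma takes the place of Taylor expansions.

\begin{lemma}\label{th:fekete}
Let $u$ and $e$ be unit fields on $\Sigma\neq\emptyset$ of degrees $m$ and
$\ell$, and let $t\in\bN$ and $\theta>0$. There is a non-empty
$T\subset\Sigma$ with $\#T\le H_\Sigma(m+t\ell)$ such that, for every
$x\in\Sigma$, the vector $u(x)$ lies within $\#T\cdot\exp(-t\theta^2/2)$ of
the span of $\{u(y):y\in T,\ \sd_e(x,y)\le\theta\}$.
\end{lemma}

\begin{proof}
Among the vectors $u(y)\otimes e(y)^{\otimes t}$, $y\in\Sigma$, choose a
basis of their span having maximal volume, and let $T$ be the set indexing
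it. The bound on $\#T$ is \eqref{eq:span}. By Cramer's rule,
\begin{gather*}
 u(x)\otimes e(x)^{\otimes t}=\sum_{y\in T}c_y\,u(y)\otimes e(y)^{\otimes t}
 \quad\text{with }|c_y|\le1.
\end{gather*}
Pairing the second factor with $e(x)^{\otimes t}$, we obtain
$u(x)=\sum_{y\in T}c_y\langle e(y),e(x)\rangle^tu(y)$. Each term with
$\sd_e(x,y)>\theta$ has norm at most $\exp(-t\theta^2/2)$.
\end{proof}

\section{A global estimate}\label{sec:global}

From now on $h$ has logarithmic defect $c$ over $k$. For $m\in\bN$, fix a
basis $s$ as in \eqref{eq:defect}, and let $u_m(x)$ be a unit vector
proportional to $s(x)$, for the standard Hermitian norm. This is a unit
field of degree $m$. The following determinant estimate, in the manner of
Bombieri--Pila \cite{BP}, is our only use of the product formula.

\begin{lemma}\label{th:global}
Let $\Sigma$ be a finite Galois stable set on which $h\le1/m$. Let
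$E\subset\Sigma$ contain a proportion at least $\alpha>0$ of every orbit in
$\Sigma$. Suppose that the vectors $u_m(x)$, $x\in E$, lie within
$\exp(-\tau)$ of a linear subspace $U$, and that
\begin{gather}
 \alpha\tau\ge2(N+3)\Delta\log(3m).\label{eq:precision}
\end{gather}
Then $H_\Sigma(m)\le(2/\alpha)\dim U$.
\end{lemma}

\begin{proof}
Set $R:=H_\Sigma(m)$ and choose $x_1,\ldots,x_R\in\Sigma$, with homogeneous
coordinates in a finite Galois extension $k'/k$, such that
$s(x_1)\wedge\cdots\wedge s(x_R)\neq0$. For a place $v$ of $k'$, set
\begin{gather*}
 \delta_v:=\frac{\|s(x_1)\wedge\cdots\wedge s(x_R)\|_v}
 {\|s(x_1)\|_v\cdots\|s(x_R)\|_v}\le1,
\end{gather*}
using Euclidean norms at the infinite places and maximum norms at the finite
ones. Sum $\log\delta_v$ with the weights $[k'_v:\bQ_v]/[k':\bQ]$. By the
product formula, the numerators contribute at least $0$. By
\eqref{eq:defect} and $\dim S_m\le(3m)^N$, each factor of the denominators
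contributes at most $1+(c+N/2)\log(3m)\le(N+2)c\log(3m)$. Since
$\delta_v\le1$, we may keep only the terms coming from the embeddings
$k'\to\bC$ which are the identity on $k$. Writing $\mathbb{E}$ for the mean
over $\sigma\in\Gal(k'/k)$, we get
\begin{gather}
 \mathbb{E}\log\|u_m(\sigma x_1)\wedge\cdots\wedge u_m(\sigma x_R)\|
 \ge-R(N+2)\Delta\log(3m).\label{eq:liouville}
\end{gather}

Let $n_\sigma$ be the number of $i$ with $\sigma x_i\in E$, so that
$\mathbb{E}\,n_\sigma\ge\alpha R$. For these $i$, decompose
$u_m(\sigma x_i)$ along $U\oplus U^\perp$, and expand the exterior product.
Every non-zero term has at least $n_\sigma-\dim U$ factors of norm
$\le\exp(-\tau)$, and all factors have norm $\le1$. So the left hand side of
\eqref{eq:liouville} is at most $R\log2-\tau(\alpha R-\dim U)$. Therefore
\begin{gather*}
 \tau(\alpha R-\dim U)\le R(N+3)\Delta\log(3m)\le\alpha\tau R/2.\qedhere
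\end{gather*}
\end{proof}

\section{Selection of Galois orbits}\label{sec:selection}

Let $\omega,\Theta\in\bN$ with $\Theta\le(\omega+1)^N$. Let $L_0$ be a
sufficiently large integer depending only on $N$, and set
\begin{gather*}
 L:=\max\{L_0,\lceil\log(3\Delta\omega)\rceil\},\qquad
 \theta:=L^{-2},\qquad \ell:=L^{6N}\omega,\\
 t:=L^{6N(N+1)+6}\Delta\Theta,\qquad
 m:=t\ell=L^{6(N+1)^2}\Delta\omega\Theta.
\end{gather*}
Then $\log m=O(L)$, so in all degrees up to $L^6m$ every Hilbert function
is at most $\exp(O(L))$.

\begin{proposition}\label{th:selection}
Let $W$ be a $k$-variety. Let $\cF$ be a non-empty finite family of orbits
$Z\subset W$ which satisfy \eqref{eq:special} and on which $h\le1/m$. Then
some form in $S_m$ vanishes on at least $L^{-3}\#\cF$ members of $\cF$
without vanishing on $W$.
\end{proposition}

\begin{proof}
Let $\Sigma$ be the union of the members of $\cF$, let $\nu_Z$ be the
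uniform probability measure on $Z$, and let $\nu$ be the mean of the $\nu_Z$
over $Z\in\cF$. Set
\begin{gather*}
 H:=H_W(\ell)\quad\text{and}\quad H^*:=\max_{Z\in\cF}H_Z(L^6\ell).
\end{gather*}
By \eqref{eq:special} and Lemma \ref{th:upper},
\begin{gather}
 H^*\le L^{6N(N+1)}\Theta\quad\text{and}\quad
 H^*\le\frac{N\omega}{L^6\ell}\,L^{6N}H=\frac{NH}{L^6}.\label{eq:Hstar}
\end{gather}

\smallskip\noindent{\itshape Step 1: a metric adapted to $\nu$.}
The function $\psi(A):=\nu(A)-2H_A(\ell)/H$ on subsets of $\Sigma$ is Galois
invariant. Since $H_A(\ell)$ is the rank of a set of vectors indexed by $A$,
we have $\psi(A\cup A')+\psi(A\cap A')\ge\psi(A)+\psi(A')$. So there is a
largest set $A_0$ maximizing $\psi$, and it is Galois stable. From
$\psi(A_0)\ge\psi(\emptyset)=0$ we get $H_{A_0}(\ell)\le H/2$, whence
$H_{A_0}(m)<H_W(m)$. If $\nu(A_0)\ge1/2$, we are done.

Otherwise, for $x\in\Sigma\setminus A_0$, let $v(x)$ be the vector of values
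at $x$ of a basis of the forms of degree $\ell$ vanishing on $A_0$. For
$A\subset\Sigma\setminus A_0$, the inequality
$\psi(A\cup A_0)\le\psi(A_0)$ says that
\begin{gather*}
 \nu(A)\le\frac2H\bigl(H_{A\cup A_0}(\ell)-H_{A_0}(\ell)\bigr)
 =\frac2H\dim\Span v(A).
\end{gather*}
In particular $v(x)\neq0$. We discard the orbits in $A_0$, which are fewer
than half, and redefine $\cF,\Sigma,\nu$ accordingly. Lemma
\ref{th:isotropic} now applies with $\lambda=4/H$. It gives a unit field $e$
of degree $\ell$ on $\Sigma$ such that, for $\sd:=\sd_e$, every ball of
radius $\pi/4$ has measure at most $16/H$.

\smallskip\noindent{\itshape Step 2: cells.}
Suppose that the points of a set $Y\subset\Sigma$ are at mutual distances
$>\theta$. The inner products between the unit vectors $e(y)^{\otimes L^6}$,
$y\in Y$, are at most $\exp(-L^2/2)$ in modulus. Any
$H_Y(L^6\ell)+1\le\exp(O(L))$ of them would have a strictly diagonally
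dominant Gram matrix, contrary to \eqref{eq:span}. Hence
\begin{gather}
 \#Y\le H_Y(L^6\ell).\label{eq:separated}
\end{gather}
Taking $Y$ maximal, we cover $\Sigma$ by $n_0\le\exp(O(L))$ closed balls
$\sB(y,\theta)$.

We now grow balls as in Leighton--Rao \cite{LR}. Start with $A=\Sigma$. As
long as $\nu(A)>1/2$, choose $y$ with
$\nu(A\cap\sB(y,\theta))\ge1/(2n_0)$, and let $r$ be the first of
$\theta,3\theta,5\theta,\ldots$ for which
\begin{gather*}
 \nu(A\cap\sB(y,r+2\theta))\le2\nu(A\cap\sB(y,r)).
\end{gather*}
Then $r\le(1+2\log_2(2n_0))\theta=O(1/L)$, so $r\le\pi/4$. Declare
$A\cap\sB(y,r)$ to be a {\itshape cell}, remove $\sB(y,r+2\theta)$ from $A$,
and repeat. The resulting cells are at mutual distances $>2\theta$, each has
measure $\le16/H$, and their total measure is at least $1/4$. By
\eqref{eq:separated}, each $Z\in\cF$ meets at most $H^*$ cells.

\smallskip\noindent{\itshape Step 3: the cost of a cell.}
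Apply Lemma \ref{th:fekete} to $u_m,e,t,\theta$. By \eqref{eq:doubling},
the resulting set $T$ satisfies
\begin{gather}
 \#T\le H_W(2m)\le2^NH_W(m).\label{eq:T}
\end{gather}
For a cell $K$, let $T_K$ be the set of points of $T$ within distance
$\theta$ of $K$, and call $\beta_K:=\#T_K/\#T$ the {\itshape cost} of $K$.
The sets $T_K$ are disjoint, so $\sum_K\beta_K\le1$. Set
\begin{gather*}
 \tau:=t\theta^2/4=L^{6N(N+1)+2}\Delta\Theta/4.
\end{gather*}
Since $\#T\le\exp(O(L))\le\exp(\tau)$, for every $x\in K$ the vector
$u_m(x)$ lies within $\exp(-\tau)$ of $\Span u_m(T_K)$.

\smallskip\noindent{\itshape Step 4: a random choice of cells.}
The sum of $\nu_Z(K)$ over all pairs of an orbit $Z\in\cF$ and a cell $K$ is
at least $\#\cF/4$. The pairs with $\nu_Z(K)<1/(16H^*)$ contribute at most
$\#\cF/16$. So do the pairs with $\beta_K>256/H$, because there are at most
$H/256$ such cells. By dyadic decomposition of the remaining values
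$\nu_Z(K)$, there is $\alpha\in[1/(16H^*),1]$ such that the pairs with
\begin{gather*}
 \alpha\le\nu_Z(K)<2\alpha\quad\text{and}\quad\beta_K\le256/H
\end{gather*}
contribute $\gg\#\cF/L$. Call these pairs {\itshape incident}. The number
$n(Z)$ of cells incident to $Z$ satisfies
\begin{gather*}
 n(Z)\le\frac1\alpha\quad\text{and}\quad
 \sum_{Z\in\cF}n(Z)\gg\frac{\#\cF}{\alpha L}.
\end{gather*}

Choose each cell independently with probability $p:=\alpha/L$. Say that $Z$
is {\itshape hit} if a cell incident to $Z$ is chosen, and that the choice
is {\itshape cheap} if the chosen cells have total cost at most $256/H+2p$.
Fix $Z$. Since $p\,n(Z)\le1$, it is hit with probability
$1-(1-p)^{n(Z)}\ge p\,n(Z)/2$. Order the cells incident to $Z$, and
condition on a given $K$ being the first chosen one among them. The other
chosen cells then have expected total cost at most $p$, and
$\beta_K\le256/H$. By Markov's inequality, the choice is cheap with
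conditional probability at least $1/2$. So the probability that $Z$ is hit
and the choice is cheap is at least $p\,n(Z)/4$. Summing over $Z$, we find
one cheap choice for which $\gg\#\cF/L^2$ orbits are hit.

\smallskip\noindent{\itshape Step 5: conclusion.}
For this choice, let $\Sigma'$ be the union of the orbits which are hit, and
$E$ the set of points of $\Sigma'$ lying in chosen cells. Let $U$ be the
span of the sets $u_m(T_K)$, for all chosen $K$. The set $E$ contains a
proportion at least $\alpha$ of every orbit in $\Sigma'$. By
\eqref{eq:Hstar} we have $\alpha\tau\ge L^2\Delta/64$, which implies
\eqref{eq:precision} because $\log(3m)=O(L)$. So Lemma \ref{th:global},
together with \eqref{eq:T}, $1/\alpha\le16H^*$, and \eqref{eq:Hstar}, gives
\begin{gather*}
 H_{\Sigma'}(m)\le\frac2\alpha\Bigl(\frac{256}{H}+\frac{2\alpha}{L}\Bigr)\#T
 \ll\Bigl(\frac{H^*}{H}+\frac1L\Bigr)H_W(m)\ll\frac{H_W(m)}{L}.
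\end{gather*}
If $L_0$ is large enough, then $H_{\Sigma'}(m)<H_W(m)$, and $\Sigma'$
contains a proportion at least $L^{-3}$ of the original family.
\end{proof}

\section{Proofs of Theorems \ref{th:count}, \ref{th:hyper}, and
\ref{th:family}}\label{sec:proofs}

\begin{proof}[Proof of Theorem $\ref{th:hyper}$]
Since $H_Z(\omega)\le(\omega+1)^N$ always holds, we may assume
$\Theta\le(\omega+1)^N$. With $L$ and $m$ as in Section
\ref{sec:selection}, set $M_0:=L^5m$, and choose $C_2$ so that $M_0\le M$.

Let $A$ be the union of all orbits in $W$ which satisfy \eqref{eq:special}
and on which $h\le1/m$. There is a family $\cF$ of at most
$H_A(M_0)\le\exp(O(L))$ of these orbits which imposes the same conditions as
$A$ on forms of degree $M_0$. Apply Proposition \ref{th:selection} to $\cF$,
remove the orbits on which the form obtained vanishes, and repeat. Once no
orbit is left, take any form in $S_m$ not vanishing on $W$. After $L^5$
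rounds no orbit is left, as $(1-L^{-3})^{L^5}\#\cF<1$. The product $P$ of
these $L^5$ forms has degree $M_0$ and vanishes on every member of $\cF$,
hence on $A$. It does not vanish on $W$, since $W$ is irreducible over $k$.

If an $M^{-1}$-small $k$-variety $Z\subset W$ satisfies \eqref{eq:special},
then so does every orbit in $Z$. Hence $A\cap Z$ is Zariski dense in $Z$,
and $P$ vanishes on $Z$.
\end{proof}

\begin{proof}[Proof of Theorem $\ref{th:count}$]
Let $\Omega$ be the set of powers of $2$ in $[1,2ND]$. For a $k$-variety $W$
and $\omega\in\Omega$, let $P_{W,\omega}$ be the form given by Theorem
\ref{th:hyper} with $\Theta=D(\omega+1)^j$. The corresponding number
\eqref{eq:M} satisfies
\begin{gather}
 M(\omega)\ll\Delta D\,\omega^{j+1}(\log(3\Delta D))^\kappa,\label{eq:Momega}
\end{gather}
so $M(\omega)\le\Lambda D^{j+2}$ if $C_1$ is large enough.

For a sequence $\underline\omega=(\omega_g,\ldots,\omega_{j+1})$ in
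$\Omega$, set $\cW_g:=\{V\}$. For $i=g,\ldots,j+1$, let $\cW_{i-1}$ be the
set of components over $k$ of the intersections
$W\cap\{P_{W,\omega_i}=0\}$, $W\in\cW_i$. The members of $\cW_i$ have
dimension $i$, and by B\'ezout's theorem the total degree of
$\cW_j=\cW_j(\underline\omega)$ is at most $\deg V\cdot\prod_iM(\omega_i)$.

Let $Z$ be one of the varieties in \eqref{eq:count}, and let $W\supset Z$ be
a $k$-variety of dimension $>j$. By \eqref{eq:chardin},
$w(Z,W)\le(j+1)D\le ND$. So there is $\omega\in\Omega$ with
$w(Z,W)\le\omega<2w(Z,W)$. Using \eqref{eq:chardin} again, we see that $Z$
satisfies \eqref{eq:special}, and hence $P_{W,\omega}$ vanishes on $Z$.
Starting from $W_g=V$, we obtain in this way a sequence $\underline\omega$
and a chain $W_g\supset\cdots\supset W_j=Z$ with $W_i\in\cW_i$ and
$\omega_i<2w(Z,W_i)$. By Lemma \ref{th:converse}, $\prod_i\omega_i\ll D$.

Thus every $Z$ belongs to $\cW_j(\underline\omega)$ for some
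$\underline\omega$ with $\prod_i\omega_i\ll D$. For such a sequence, by
\eqref{eq:Momega}, the total degree of $\cW_j(\underline\omega)$ is
\begin{gather*}
 \ll\deg V\cdot\bigl(\Delta D(\log(3\Delta D))^\kappa\bigr)^{g-j}D^{j+1}.
\end{gather*}
There are $\ll(\log(3D))^{g-j}$ sequences, and \eqref{eq:count} follows.
\end{proof}

\begin{proof}[Proof of Theorem $\ref{th:family}$]
For a $k$-variety $W$, let $P_W$ be the form given by Theorem
\ref{th:hyper}. Let $\cW$ be the smallest family which contains $\bP^N$ and,
with each $W$, contains the components over $k$ of $W\cap\{P_W=0\}$. The
bound on the degrees is B\'ezout's theorem.

Given $Y$ and $x$, let $W$ be a minimal member of $\cW$ containing $x$. If
$W\not\subset Y$, then one of the forms defining $Y$ vanishes on the orbit
of $x$ but not on $W$, so this orbit satisfies \eqref{eq:special}. Then
$P_W(x)=0$, contrary to the minimality of $W$.
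\end{proof}

\section{Proofs of Theorems \ref{th:dynamics} and \ref{th:orbits}}
\label{sec:dynamics}

Let $f$ be an endomorphism of $\bP^N$ of algebraic degree $d>1$ over $k$.
Its canonical height $\hat h_f\ge0$ is Galois invariant and satisfies
$\hat h_f\circ f=d\cdot\hat h_f$, and $c_f:=\sup|\hnv-\hat h_f|$ is finite
\cite{CS}. The following is a version of the constructions in
\cite{Baker,Looper}.

\begin{lemma}\label{th:basis}
The height $\hat h_f$ has logarithmic defect $c$ over every finite extension
of $k$, for some $c$ independent of the extension.
\end{lemma}

\begin{proof}
Let $F=(F_0,\ldots,F_N)$ be a homogeneous lift of $f$. By the
Nullstellensatz, there is $\rho\ge d$ such that $S_m=S_{m-d}\cdot F^*S_1$
for all $m>\rho$. So for every $m$ we have $S_m=S_{e_0}\cdot F^*S_{m'}$,
with $0\le e_0\le\rho$ and $m=e_0+dm'$. Repeating this for $m'$, we obtain
\begin{gather*}
 S_m=\prod_{i=0}^n(F^i)^*S_{e_i},\qquad
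 m=\sum_{i=0}^ne_id^i,\qquad 0\le e_i\le\rho,\qquad n\le\log_dm.
\end{gather*}
Thus $S_m$ is spanned by the products $\prod_i\mu_i\circ F^i$, where $\mu_i$
is a monomial of degree $e_i$. The vector of the values of all these
products at $x$ has Weil height
\begin{gather*}
 \sum_{i=0}^ne_i\hnv(f^i(x))\le m\cdot\hat h_f(x)+\rho(n+1)c_f.
\end{gather*}
Extracting a basis does not increase the height, and a basis over $k$
remains a basis over any extension.
\end{proof}

\begin{proof}[Proof of Theorem $\ref{th:dynamics}$]
By Fakhruddin \cite[Corollary 2.2]{Fakhruddin}, a power $\cL^{\otimes e}$
embeds $X$ over $k$ in some $\bP^N$ in such a way that $f$ extends to an
endomorphism of $\bP^N$ of algebraic degree $d$. This multiplies the
canonical height by $e$ and degrees in dimension $j$ by $e^j$. Constant
factors are absorbed by increasing $b$, so we may work in $\bP^N$, where
Lemma \ref{th:basis} applies.

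The bound for the total degree in (i) is Theorem \ref{th:count} for $V=X$.
For $D'\le D$, the same theorem shows that $O((D')^g(\log D)^{(\kappa+1)g})$
of these subvarieties have degree in $(D'/2,D']$. Summing over dyadic
intervals bounds their number. For (ii), apply Theorem \ref{th:hyper} with
$W=X$, $\Theta=D$, and $\omega=g\lceil D^{1/g}\rceil$. Every orbit of
degree $\le D$ satisfies \eqref{eq:special}, since
$H_X(\omega)\ge\binom{\omega+g}{g}>D$. For (iii), apply Theorem
\ref{th:count} over $k'$ to the components of $X$ over $k'$, with $j=0$ and
with the degree bound $1$.
\end{proof}

\begin{proof}[Proof of Theorem $\ref{th:orbits}$]
Set $D:=\lfloor n^{-\kappa-1}d^{nN/(N+1)}\rfloor$, so that
$\Lambda=O(n^{\kappa+1})$ in Theorem \ref{th:count}. Periodic points have
height $0$. If $N=1$ and $f^n(x)=a(x)$, then
\begin{gather*}
 d^n\hat h_f(x)=\hat h_f(a(x))\le(\deg a)\hat h_f(x)+O(1).
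\end{gather*}
Hence $\hat h_f(x)=O(d^{-n})$, whereas $\Lambda D^2=O(n^{-\kappa-1}d^n)$. So
in both cases $\hat h_f\le(\Lambda D^2)^{-1}$ on $\Sigma_n$ for large $n$,
and in both cases $\#\Sigma_n=O(d^{nN})$.

By Theorem \ref{th:count}, the number of points of $\Sigma_n$ of degree
$\le D$ is at most $\Lambda^ND^{N+1}=O(n^{-\kappa-1}d^{nN})$. Summing over
dyadic intervals as above, these points form
$O(\Lambda^ND^N)=O(d^{nN^2/(N+1)})$ orbits. The other points form at most
$\#\Sigma_n/D=O(n^{\kappa+1}d^{nN^2/(N+1)})$ orbits.
\end{proof}

\section{Optimality and a further example}\label{sec:examples}

In the first two examples $V=\bP^g$ and $h=\hnv$, which is the canonical
height of the power map and has logarithmic defect $1$. All the subvarieties
in them are preperiodic and contain a dense set of torsion points.

\begin{example}[the exponent of $D$]
Let $k=\bQ$. For $j=0$, consider the points $(1:\zeta_1:\cdots:\zeta_g)$
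where $\zeta_1$ is a root of unity of some order $n\le D$ and
$\zeta_2^n=\cdots=\zeta_g^n=1$. They have degree $\le D$, and their number
is $\sum_{n\le D}\varphi(n)n^{g-1}\gg D^{g+1}$.

For $0<j<g$, the subtori of $\mathbb{G}_m^g$ of dimension $j$ correspond to
the primitive sublattices of $\bZ^g$ of rank $j$. Let
$a_1,\ldots,a_g\in\bZ^j$ be the columns of a basis matrix of such a lattice.
The closure of the subtorus in $\bP^g$ has degree $j!$ times the volume of
the convex hull of $0,a_1,\ldots,a_g$. This is comparable to the largest
$j\times j$ minor, and hence to the determinant of the lattice. By Schmidt
\cite{Schmidt}, the number of these lattices with determinant $\le T$ is
asymptotic to a positive multiple of $T^g$. So there are $\gg D^g$ subtori
whose degrees are $\le D$ and $\gg D$, and their total degree is
$\gg D^{g+1}$.
\end{example}

\begin{example}[the exponent of the degree of $k$]
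Let $p$ be a prime, $k$ the $p$-th cyclotomic field, and $D=1$. The
equations $x_i=\zeta_ix_0$ $(1\le i\le g-j)$ with $\zeta_i^p=1$ define
$p^{g-j}>[k:\bQ]^{g-j}$ linear subspaces of dimension $j$ over $k$.
\end{example}

Theorem \ref{th:count} also applies to some maps which are not polarized.

\begin{example}[H\'enon maps]
Let $P\in k[z]$ have degree $d>1$ and let $\delta\in k^*$. The orbits of the
map $(z_0,z_1)\mapsto(z_1,P(z_1)-\delta z_0)$ are the sequences with
$z_{i+1}+\delta z_{i-1}=P(z_i)$. For $i\ge0$, as polynomials in $z_0,z_1$,
the functions $z_{1+i}$ and $z_{-i}$ have leading forms proportional to
$z_1^{d^i}$ and $z_0^{d^i}$. So the polynomials of degree $\le m$ have a
basis consisting of products of the $z_{1+i}$ and $z_{-i}$, $i\le\log_dm$,
with exponents $<d$. The terms of periodic sequences have uniformly bounded
height, as one sees by looking at a largest term at each place. Hence the
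function on $\bP^2(\Qb)$ equal to $0$ at the periodic points and to
$+\infty$ elsewhere has logarithmic defect. By Theorem \ref{th:count}, there
are $O(D^3(\log D)^{2\kappa+2})$ periodic points of degree $\le D$.
\end{example}

\begin{thebibliography}{99}

\bibitem{Baker} M. Baker, \emph{A lower bound for average values of
dynamical Green's functions}, Math. Res. Lett. \textbf{13} (2006), 245--257.

\bibitem{Barthe} F. Barthe, \emph{On a reverse form of the Brascamp--Lieb
inequality}, Invent. Math. \textbf{134} (1998), 335--361.

\bibitem{BP} E. Bombieri and J. Pila, \emph{The number of integral points on
arcs and ovals}, Duke Math. J. \textbf{59} (1989), 337--357.

\bibitem{BD} J.-Y. Briend and J. Duval, \emph{Exposants de Liapounoff et
distribution des points p\'eriodiques d'un endomorphisme de $\mathbf{CP}^k$},
Acta Math. \textbf{182} (1999), 143--157.

\bibitem{CS} G. Call and J. Silverman, \emph{Canonical heights on varieties
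with morphisms}, Compositio Math. \textbf{89} (1993), 163--205.

\bibitem{Chardin} M. Chardin, \emph{Une majoration de la fonction de Hilbert
et ses cons\'equences pour l'interpolation alg\'ebrique}, Bull. Soc. Math.
France \textbf{117} (1989), 305--318.

\bibitem{CP} M. Chardin and P. Philippon, \emph{R\'egularit\'e et
interpolation}, J. Algebraic Geom. \textbf{8} (1999), 471--481.

\bibitem{Fakhruddin} N. Fakhruddin, \emph{Questions on self maps of
algebraic varieties}, J. Ramanujan Math. Soc. \textbf{18} (2003), 109--122.

\bibitem{FR} C. Favre and J. Rivera-Letelier, \emph{\'Equidistribution
quantitative des points de petite hauteur sur la droite projective},
Math. Ann. \textbf{335} (2006), 311--361.

\bibitem{Forster} J. Forster, \emph{A linear lower bound on the unbounded
error probabilistic communication complexity}, J. Comput. System Sci.
\textbf{65} (2002), 612--625.

\bibitem{GR} \'E. Gaudron and G. R\'emond, \emph{Nombre de petits points sur
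une vari\'et\'e ab\'elienne}, J. Inst. Math. Jussieu (2025).

\bibitem{GT} T. Gauthier and J. Taflin, \emph{Sparsity and uniformity in
dynamical Manin--Mumford problems}, arXiv:2610.15169.

\bibitem{GTZ} D. Ghioca, T. Tucker, and S. Zhang, \emph{Towards a dynamical
Manin--Mumford conjecture}, Int. Math. Res. Not. (2011), 5109--5122.

\bibitem{Hutz} B. Hutz, \emph{Good reduction and canonical heights of
subvarieties}, arXiv:1603.00860.

\bibitem{JY} Z. Ji and J. W. Yap, \emph{Non-archimedean rigidity and the
uniform dynamical Manin--Mumford for $(\bP^1)^n$}, arXiv:2610.40152.

\bibitem{LR} T. Leighton and S. Rao, \emph{Multicommodity max-flow min-cut
theorems and their use in designing approximation algorithms}, J. ACM
\textbf{46} (1999), 787--832.

\bibitem{Looper} N. Looper, \emph{Arakelov--Green's functions for dynamical
systems on projective varieties}, arXiv:2404.06981.

\bibitem{Masser} D. Masser, \emph{Small values of the quadratic part of the
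N\'eron--Tate height on an abelian variety}, Compositio Math. \textbf{53}
(1984), 153--170.

\bibitem{MR} M. Matolcsi and I. Ruzsa, \emph{Sumsets and the convex hull},
Additive number theory, Springer, 2010, 221--227.

\bibitem{Okounkov} A. Okounkov, \emph{Brunn--Minkowski inequality for
multiplicities}, Invent. Math. \textbf{125} (1996), 405--411.

\bibitem{Oku} Y. Okuyama, \emph{Algebraic zeros divisors on the projective
line having small diagonals and small heights and their application to
adelic dynamics}, arXiv preprint, July 2013.

\bibitem{Schmidt} W. M. Schmidt, \emph{Asymptotic formulae for point
lattices of bounded determinant and subspaces of bounded height}, Duke
Math. J. \textbf{35} (1968), 327--339.

\bibitem{Walsh} M. Walsh, \emph{The polynomial method over varieties},
Invent. Math. \textbf{222} (2020), 469--512.

\bibitem{Yap} J. W. Yap, \emph{Quantitative equidistribution of small points
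for canonical heights}, arXiv:2410.21679.

\bibitem{Yuan} X. Yuan, \emph{Big line bundles over arithmetic varieties},
Invent. Math. \textbf{173} (2008), 603--649.

\bibitem{Zhang} S. Zhang, \emph{Small points and adelic metrics},
J. Algebraic Geom. \textbf{4} (1995), 281--300.

\end{thebibliography}

\end{document}
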